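\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\uu}{\boldsymbol{\mathsf{u}}}
\newcommand{\tp}{{\scriptscriptstyle\mathsf{T}}}
\newcommand{\F}{{\scriptscriptstyle\mathsf{F}}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Numerical stability and tensor rank: a square-root law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that speeding up matrix multiplication by a factor $\lambda$ costs a factor $\sqrt{\lambda}$ in accuracy. In the standard model of floating point arithmetic, every division-free straight-line program, deterministic or randomized, that multiplies $n\times n$ matrices with $n^3/\lambda$ multiplications has an entrywise error constant of at least $n\sqrt{\lambda}/21$; the conventional algorithm achieves $O(n\log n)$. This is a normwise and quantitative counterpart of Miller's theorem of 1975. We then construct algorithms showing that the square root is the correct law. With random sign scaling, they meet the lower bound up to logarithmic factors for $\lambda\le\exp(\log^c n)$, $c<1/2$, and up to a factor $O(\lambda^{\varepsilon}\log n)$ when $\lambda$ is a small enough power of $n$. As a complement, we prove that for the product of an $n\times k$ and a $k\times n$ matrix, with $k$ fixed and $n\to\infty$, every algorithm attaining the tensor rank has a growth factor at least $\sqrt{k}-o(1)$ times the tensor nuclear norm.
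\end{abstract}

\maketitle

\section{Introduction}

A year after Strassen \cite{Strassen69} showed that $n\times n$ matrices can be multiplied with far fewer than $n^3$ multiplications, Brent \cite{Brent} analyzed the rounding errors of the new algorithm and obtained a bound weaker than the conventional one. Miller \cite{Miller} proved that some weakening is unavoidable: a polynomial algorithm satisfying the componentwise bound $|AB-\widehat C|\le f(n)\uu|A||B|+O(\uu^2)$ must use $n^3$ multiplications. The analysis of fast algorithms has since relied on normwise bounds such as
\begin{equation}\label{eq:normwise}
\norm{AB-\widehat C}_{\max}\le \mu\,\norm{A}_{\max}\norm{B}_{\max}\uu+O(\uu^2),
\end{equation}
on which Miller's theorem is silent. With pairwise summation, the conventional algorithm satisfies \eqref{eq:normwise} with $\mu\le n(1+\lceil\log_2n\rceil)$. The constants known for fast algorithms are larger by a power of $n$ \cite{Ballard,BiniLotti,DDHK,DPS,Higham}. Does a fast algorithm have to be less accurate in this sense, and if so, by how much?

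Dai and Lim \cite{DaiLim} put questions of this kind in tensorial form. A bilinear algorithm is a decomposition of a $3$-tensor. Its number of terms measures speed and is minimized by the tensor rank; its growth factor bounds the forward error and is minimized by the tensor nuclear norm. They exhibited an algorithm for complex multiplication that attains both minima, and remarked that one should not expect this in general. Subsequent work minimized growth factors over the orbit of a given algorithm \cite{DPS}, and the optimum among $2\times2$ algorithms with seven multiplications is now known \cite{Xie}. These results, like the earlier optimality result of Bini and Lotti \cite{BiniLotti}, concern particular families. We know of no published lower bound on $\mu$ that applies to all algorithms and grows with the speedup.

We give such a bound and show that it has the right form. Let $\mu(n,r)$ be the best error constant of a possibly randomized program that multiplies $n\times n$ matrices with at most $r$ nonscalar multiplications. The inputs and rounding errors are worst-case, and the error in each entry is averaged over the program's own random choices; see Definition~\ref{def:program}.

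\begin{theorem}[Square-root law]\label{thm:main}\leavevmode
\begin{enumerate}[\upshape (i)]
\item For all $n$ and all $\lambda\ge1$,
\[
\mu(n,n^3/\lambda)\ge \frac{n\sqrt\lambda}{21}.
\]
\item Fix $c<1/2$. For all large $n$ and all $2\le\lambda\le\exp(\log^cn)$,
\[
\mu(n,n^3/\lambda)=O(n\sqrt{\lambda}\log^3n).
\]
\item For every $\varepsilon>0$ there is a $\delta>0$ such that, for all large $n$ and all $1\le\lambda\le n^\delta$,
\[
\mu(n,n^3/\lambda)=O(n\lambda^{1/2+\varepsilon}\log n).
\]
\end{enumerate}
\end{theorem}

Thus a program that is as accurate as the conventional one, up to logarithmic factors, needs $n^3$ multiplications, up to logarithmic factors. A program with $O(n^\rho)$ multiplications has $\mu=\Omega(n^{(5-\rho)/2})$, and the exponent $(5-\rho)/2$ is exact to first order at $\rho=3$. At the exponent $9/4$ of \cite{OpenAI}, the lower bound is of order $n^{11/8}$. The article has three parts.
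\begin{description}
\item[Lower bounds] Theorem~\ref{thm:growth} is an inequality between the number of terms and the entrywise growth factor that holds for any bilinear operator. For matrix multiplication it shows, among other things, that the arithmetic exponent and the stability exponent of \cite{Ballard,BiniLotti} always add up to at least $4$. Theorem~\ref{thm:error} turns it into a lower bound on the forward error itself.

\item[A new algorithm] In the growth factor that governs Theorem~\ref{thm:main}, Strassen's recursion pays about $\lambda^{9.2}$ for a speedup of $\lambda$. Aggregating $\lambda$ independent products in the manner of Pan \cite{Pan,SB} pays $\lambda$. Our algorithm pays $O(\sqrt{\lambda}\log^{3/2}\lambda)$. It rests on an identity, built from the four lines of $\mathbb{F}_3^2$, that halves the number of multiplications and leaves a remainder much cheaper than a matrix product.

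\item[Tensor nuclear norm] For thin matrix products we prove that the fastest algorithms, in the sense of \cite{DaiLim}, are less stable than the stablest by an arbitrarily large factor (Corollary~\ref{cor:thin}).
\end{description}

Two limitations should be stated at once. The lower bound concerns the standard model, in which any operation may commit a relative error of size $\uu$. It does not cover programs that branch or divide, or that rely on certain floating point operations being exact. The new algorithm serves to locate the optimum; the matrix sizes it requires are impractical.

\subsection*{Conventions}
All spaces are real, and a linear functional is identified with its vector of coefficients. We write $\norm{\,\cdot\,}_p$ for the entrywise $\ell_p$-norm of a vector or matrix, $\norm{\,\cdot\,}_{\max}$ for the largest absolute value of an entry, and $\uu$ for the unit roundoff. The product of an $m\times k$ and a $k\times n$ matrix is the bilinear operator $\beta_{m,k,n}$.

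\section{Bilinear stability}\label{sec:defs}

A \emph{decomposition} of a bilinear operator $\beta:\R^{n_1}\times\R^{n_2}\to\R^{n_3}$ is a list $\D=(\varphi_t,\psi_t,w_t)_{t=1}^r$ with
\[
\beta(u,v)=\sum_{t=1}^r\varphi_t(u)\psi_t(v)w_t .
\]
The least possible $r$ is $\rank(\beta)$.

\begin{definition}
The \emph{growth factor} of $\D$ and, for $1\le p\le 2$, its \emph{entrywise growth factors} are
\[
\gamma(\D)\coloneqq\sum_{t=1}^r\norm{\varphi_t}_2\norm{\psi_t}_2\norm{w_t}_2,\qquad
E_p(\D)\coloneqq\max_{1\le z\le n_3}\sum_{t=1}^r\norm{\varphi_t}_p\norm{\psi_t}_p|w_{tz}|.
\]
\end{definition}

The first is the growth factor of \cite{DaiLim} for Euclidean norms, and its minimum is the nuclear norm $\norm{\beta}_\nu$. The factor $E_2$ is what the proof of \cite[Theorem~3.3]{DaiLim} produces before $|w_{tz}|$ is replaced by $\norm{w_t}_2$; it is studied in its own right in \cite{DPS}. The factor $E_1$ is the stability factor of \cite{Ballard,BiniLotti}. All three are multiplicative under the Kronecker product $\otimes$ of decompositions, which corresponds to applying one algorithm blockwise and another to the blocks. The conventional algorithm for $\beta_{m,k,n}$ has $E_p=k$. Strassen's has $E_2=4+2\sqrt2$, so each of its levels buys a speedup of $8/7$ for a factor of $2+\sqrt2\approx(8/7)^{9.2}$.

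A large growth factor is by itself only a weak upper bound on the error. To obtain lower bounds we need the error itself.

\begin{definition}\label{def:program}
A \emph{program} for $\beta_{m,k,n}$ is a straight-line program that computes $AB$, in exact arithmetic, from the entries of $A$ and $B$ and from real constants by the operations $+,-,\times$. A multiplication is \emph{nonscalar} if neither operand is a constant polynomial. In floating point arithmetic the result of operation $g$ is multiplied by $1+\delta_g$, where $|\delta_g|\le\uu$, and the program returns a matrix $\widehat C$. The largest possible error in entry $(i,j)$ is then $e_{ij}(A,B)\uu+O(\uu^2)$, where
\[
e_{ij}(A,B)\coloneqq\sum_g\biggl|\frac{\partial\widehat C_{ij}}{\partial\delta_g}\Big|_{\delta=0}\biggr|.
\]
A \emph{randomized program} is a finitely supported probability distribution on programs. Its \emph{error constant} is
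\[
\mu\coloneqq\sup_{(A,B)\ne0}\;\max_{i,j}\;\frac{\Ex\,e_{ij}(A,B)}{\max(\norm{A}_{\max},\norm{B}_{\max})^2}.
\]
We let $\mu(n,r)$ be the infimum of $\mu$ over the randomized programs for $\beta_{n,n,n}$ that always use at most $r$ nonscalar multiplications.
\end{definition}

Any constant for which \eqref{eq:normwise} holds is at least the error constant. The denominator is chosen so that the lower bound is also meaningful for programs that mix entries of $A$ and $B$ in the same factor. Our upper bounds hold with $\norm{A}_{\max}\norm{B}_{\max}$ in the denominator.

\section{Lower bounds}\label{sec:lower}

\subsection{Growth factor and number of terms}

The idea is to cut $\beta$ into linear maps, each of which needs many terms, and to charge a term for every piece that it serves. An unweighted count of this kind underlies Jukna's bound for depth-two circuits \cite{Jukna}. To handle arbitrary real coefficients we use Rotfel'd's inequality \cite[Chapter~IV]{Bhatia}: for $0<\theta\le1$, the function $X\mapsto\sum_j\sigma_j(X)^\theta$ of the singular values is subadditive.

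Let $J_1,\dots,J_N$ be disjoint sets of coordinates of $\R^{n_2}$, and let $K_1,\dots,K_N$ be disjoint sets of coordinates of $\R^{n_3}$. The corresponding \emph{blocks} of $\beta$ are the linear maps
\[
\beta_i:\R^{n_1}\to\R^{J_i\times K_i},\qquad u\mapsto\bigl(\beta(u,\mathbf e_j)_z\bigr)_{j\in J_i,\,z\in K_i},
\]
where $\mathbf e_j$ is the $j$th standard basis vector.

\begin{theorem}[Growth factor and speed]\label{thm:growth}
Let $1\le p\le2$, $\theta=p/(p+1)$, and $\Sigma=\sum_{i,j}\sigma_j(\beta_i)^\theta$. Every decomposition $\D$ of $\beta$ with $r$ terms satisfies
\begin{equation}\label{eq:growth}
n_3E_p(\D)\ge\sum_{t=1}^r\norm{\varphi_t}_2\norm{\psi_t}_p\norm{w_t}_1\ge\Sigma\,(\Sigma/r)^{1/p}.
\end{equation}
\end{theorem}

\begin{proof}
For the first inequality, bound the maximum in $E_p$ from below by the mean and use $\norm{\varphi_t}_p\ge\norm{\varphi_t}_2$.

For the second, let $\psi_t^{(i)}$ and $w_t^{(i)}$ be the subvectors indexed by $J_i$ and $K_i$. Then $\beta_i$ is the sum over $t$ of the maps $u\mapsto\varphi_t(u)\,\psi_t^{(i)}\otimes w_t^{(i)}$. Each has rank at most one and norm $\norm{\varphi_t}_2\norm{\psi_t^{(i)}}_2\norm{w_t^{(i)}}_2$. By Rotfel'd's inequality,
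\[
\Sigma\le\sum_{t=1}^r\norm{\varphi_t}_2^\theta\sum_{i=1}^N\norm{\psi_t^{(i)}}_p^\theta\norm{w_t^{(i)}}_1^\theta .
\]
Since $\theta/p+\theta=1$, H\"older's inequality bounds the inner sum by $\norm{\psi_t}_p^\theta\norm{w_t}_1^\theta$. With $\Lambda_t=\norm{\varphi_t}_2\norm{\psi_t}_p\norm{w_t}_1$ we get
\[
\Sigma\le\sum_t\Lambda_t^\theta\le r^{1-\theta}\Bigl(\sum_t\Lambda_t\Bigr)^\theta,
\]
and $1/\theta=1+1/p$ gives \eqref{eq:growth}.
\end{proof}

\begin{corollary}\label{cor:growth}
For $\beta_{m,k,n}$, inequality \eqref{eq:growth} holds with $\Sigma=mkn$. In particular, every decomposition with $r$ terms has
\[
E_p(\D)\ge k\,(mkn/r)^{1/p},\qquad 1\le p\le 2.
\]
\end{corollary}

\begin{proof}
Let $J_i$ be the $i$th column of $B$ and $K_i$ the $i$th column of $AB$. Each of the $n$ blocks is the map $A\mapsto A^\tp$, which has $mk$ singular values equal to $1$.
\end{proof}

For an $n\times n$ scheme with $r$ multiplications, the case $p=1$ reads $\log_nr+\log_nE_1\ge4$.

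\subsection{Forward error}

We pass from growth factors to errors by trying random inputs.

\begin{lemma}\label{lem:cube}
If $U$ is uniform on a cube $[-1,1]^M$ and $\ell,\ell'$ are linear functionals, then
\[
\Ex|\ell(U)\ell'(U)|\ge\norm{\ell}_2\norm{\ell'}_2/(2e^2).
\]
\end{lemma}

\begin{proof}
Assume $\norm{\ell}_2=\norm{\ell'}_2=1$. By Ball's theorem \cite{Ball}, every hyperplane section of the unit cube has volume at most $\sqrt2$, so $\ell(U)$ has density at most $1/\sqrt2$. Hence $|\ell(U)|$ stochastically dominates the uniform distribution on $[0,1/\sqrt2]$, and $\Ex\log|\ell(U)|\ge-1-\log\sqrt2$. The same holds for $\ell'$. Now apply Jensen's inequality to the exponential function.
\end{proof}

\begin{theorem}[Forward error and speed]\label{thm:error}
A randomized program for $\beta_{m,k,n}$ that uses at most $r$ nonscalar multiplications has error constant
\[
\mu\ge\frac{k}{21}\sqrt{\frac{mkn}{r}}.
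\]
\end{theorem}

\begin{proof}
Assume $\mu<\infty$ and consider one program in the support. We first extract its quadratic part, as in \cite{Strassen73}, while keeping track of the errors.

Let multiplication $g$ have operands $x_g$ and $y_g$. Let the $m\times n$ matrix $W_g$ be the derivative of the output with respect to an additive perturbation of $x_gy_g$. All of these are polynomials in $(A,B)$, and
\[
\partial\widehat C/\partial\delta_g\big|_{\delta=0}=x_gy_gW_g.
\]
Write $L(x)$ and $Q(x)$ for the homogeneous parts of degrees one and two of a polynomial $x$. Then $Q$ vanishes on inputs and constants, and
\[
Q(x\pm y)=Q(x)\pm Q(y),\qquad Q(xy)=x(0)Q(y)+y(0)Q(x)+L(x)L(y).
\]
Apart from the source term $L(x)L(y)$, these are the rules by which first-order perturbations propagate through the program at $A=B=0$. By linearity,
\begin{equation}\label{eq:quadratic}
AB=\sum_g\ell_g\ell_g'\,W_g(0),\qquad \ell_g\coloneqq L(x_g),\quad\ell_g'\coloneqq L(y_g).
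\end{equation}
We keep only the nonzero terms. They come from nonscalar multiplications, so there are at most $r$ of them.

For each such term $x_g(0)=y_g(0)=0$. Otherwise $x_gy_g$ would have a nonzero constant or linear part, hence so would some entry of $x_gy_gW_g$, and letting $(A,B)\to0$ along a generic ray would give $\mu=\infty$. Therefore the value of $x_gy_gW_g$ at $(sA,sB)$ is $s^2\ell_g\ell_g'W_g(0)+O(s^3)$. Letting $s\to0$ in the definition of $\mu$, we find
\[
\Ex\sum_g|\ell_g(A,B)\,\ell'_g(A,B)|\,|W_g(0)_{ij}|\le\mu
\]
for all $i,j$ and all $A,B$ with entries in $[-1,1]$. The expectation here is over the choice of program. Sum over $i,j$, average over uniformly random $A,B$, and apply Lemma~\ref{lem:cube}:
\begin{equation}\label{eq:avg}
mn\,\mu\ge\frac1{2e^2}\,\Ex\sum_g\norm{\ell_g}_2\norm{\ell_g'}_2\norm{W_g(0)}_1 .
\end{equation}

Finally, write $\ell_g=\varphi_g(A)+\psi'_g(B)$ and $\ell'_g=\varphi'_g(A)+\psi_g(B)$. The bilinear part of \eqref{eq:quadratic} is a decomposition of $\beta_{m,k,n}$ with at most $2r$ terms, namely $(\varphi_g,\psi_g,W_g(0))$ and $(\varphi'_g,\psi'_g,W_g(0))$. By Cauchy--Schwarz,
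\[
\norm{\ell_g}_2\norm{\ell'_g}_2\ge\norm{\varphi_g}_2\norm{\psi_g}_2+\norm{\varphi'_g}_2\norm{\psi'_g}_2 .
\]
So by \eqref{eq:growth} with $p=2$ and $\Sigma=mkn$, the sum in \eqref{eq:avg} is at least $(mkn)^{3/2}/\sqrt{2r}$ for every program in the support. As $2\sqrt2e^2<21$, the result follows.
\end{proof}

This proves Theorem~\ref{thm:main}(i).

\section{A new fast matrix multiplication algorithm}\label{sec:upper}

Throughout this section $q$ is a power of $3$ and $V$ is a vector space over $\mathbb{F}_3$ with $q$ elements. The space $V$ only indexes entries; all arithmetic is real.

\subsection{Two identities}

There is a simple operator for which a speedup of $2$ costs only $\sqrt2$. Let $S$ multiply a $q\times q$ matrix $B$ by two vectors $A(0,\cdot)$ and $A(1,\cdot)$ from \emph{opposite} sides. With the products
\[
M(y_0,y_1)=\bigl(A(0,y_0)+A(1,y_1)\bigr)B(y_0,y_1),\qquad y_0,y_1\in V,
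\]
its outputs are
\begin{equation}\label{eq:S}
\begin{aligned}
\sum_{y_0}A(0,y_0)B(y_0,y_1)&=\sum_{y_0}M(y_0,y_1)-A(1,y_1)\sum_{y_0}B(y_0,y_1),\\
\sum_{y_1}A(1,y_1)B(y_0,y_1)&=\sum_{y_1}M(y_0,y_1)-A(0,y_0)\sum_{y_1}B(y_0,y_1).
\end{aligned}
\end{equation}
This decomposition has $q^2+2q$ terms and $E_2=\sqrt2q+\sqrt q$, against $2q^2$ terms and $E_2=q$ for direct evaluation. The device goes back to Winograd \cite{Winograd} and Pan \cite{Pan}, and $S$ is essentially a summand of the square of the tensor that Strassen used for the laser method \cite{Strassen87}.

In a matrix product, all rows of $A$ meet $B$ from the \emph{same} side, and \eqref{eq:S} does not apply. The next identity overcomes this. It computes a matrix product with half the usual number of multiplications, at the cost of a factor $\sqrt2$, and arranges for the unwanted terms to be copies of a high power of $S$.

\begin{lemma}\label{lem:identity}
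For every $h\ge1$ there are bilinear operators $H$ and $J_{ab}$, $a,b\in\{0,1\}$, with
\begin{equation}\label{eq:identity}
\beta_{2^h,2q^h,2q^h}=H-J_{00}-J_{01}-J_{10}-J_{11}
\end{equation}
and the following properties.
\begin{enumerate}[\upshape (a)]
\item $H$ has a decomposition with $2^{h+1}q^{2h}$ terms and $E_2=2\sqrt2q^h$, in which each linear functional has at most four nonzero coefficients.
\item Each $J_{ab}$ equals $S^{\otimes h}$ after a reindexing of the inputs and outputs that it involves. Each output is involved in exactly two of the $J_{ab}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define four maps $V^2\to V$ by
\[
\eta_0(v,v')=v,\qquad\eta_1(v,v')=v',\qquad\zeta_0(v,v')=v+v',\qquad\zeta_1(v,v')=v-v'.
\]
Up to sign, these are all the nonzero linear forms in two variables over $\mathbb{F}_3$. So any two of them are coordinates on $V^2$, and the other two are, up to sign, their sum and their difference. Writing $\bar a=1-a$, there are therefore signs $c_{ab}=\pm1$ with
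\begin{equation}\label{eq:lines}
\eta_{\bar a}=\pm(\eta_a+c_{ab}\zeta_b),\qquad\zeta_{\bar b}=\pm(\eta_a-c_{ab}\zeta_b).
\end{equation}
For $x=(x_1,\dots,x_h)\in(V^2)^h$ and $\alpha\in\{0,1\}^h$, put
\[
\eta_ax\coloneqq\bigl(\eta_a(x_i)\bigr)_{i=1}^h,\qquad
\zeta_b^\alpha x\coloneqq\bigl((-1)^{\alpha_i}\zeta_b(x_i)\bigr)_{i=1}^h .
\]
For all $a,b,\alpha$, the map $x\mapsto(\eta_ax,\zeta^\alpha_bx)$ is a bijection onto $V^h\times V^h$.

Index the rows of $A$ by $\alpha\in\{0,1\}^h$, the inner dimension by $(a,j)\in\{0,1\}\times V^h$, and the columns of $B$ by $(b,l)\in\{0,1\}\times V^h$. We describe each operator by the trilinear form obtained by pairing its output with a matrix $C$. Let $H$ be
\begin{equation}\label{eq:H}
\frac12\sum_{\alpha,\,x}\sum_{\epsilon=\pm1}
\biggl[\sum_{a'}\epsilon^{a'}A(\alpha;a',\eta_{a'}x)\biggr]
\biggl[\sum_{a,b}\epsilon^{a+b}B(a,\eta_ax;b,\zeta_b^\alpha x)\biggr]
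\biggl[\sum_{b'}\epsilon^{b'}C(\alpha;b',\zeta_{b'}^\alpha x)\biggr].
\end{equation}
This is a decomposition with $2^{h+1}q^{2h}$ terms. Each output occurs in $2q^h$ of them with coefficient $\pm1/2$, and the two functionals in each term have norms $\sqrt2$ and $2$. This gives (a).

The sum over $\epsilon$ retains the monomials with $a'+a+b+b'$ even. Those with $(a',b')=(a,b)$ add up to the matrix product, by the bijection above. The others have $(a',b')=(\bar a,\bar b)$ and add up to $\sum_{a,b}J_{ab}$, where
\[
J_{ab}\coloneqq\sum_{\alpha,\,x}A(\alpha;\bar a,\eta_{\bar a}x)\,B(a,\eta_ax;b,\zeta_b^\alpha x)\,C(\alpha;\bar b,\zeta_{\bar b}^\alpha x).
\]
This proves \eqref{eq:identity}. It also shows that the output $(\alpha;b',l)$ is involved only in $J_{0\bar b'}$ and $J_{1\bar b'}$.

Fix $a$ and $b$, and reindex the entry $B(a,j;b,l)$ by
\[
y_{i,0}=j_i+c_{ab}l_i,\qquad y_{i,1}=j_i-c_{ab}l_i,\qquad i=1,\dots,h.
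\]
This is a bijection, and it does not depend on $\alpha$. If $(j,l)=(\eta_ax,\zeta^\alpha_bx)$, then $\zeta_b(x_i)=(-1)^{\alpha_i}l_i$, so \eqref{eq:lines} gives
\[
(\eta_{\bar a}x)_i=\pm y_{i,\alpha_i},\qquad(\zeta^\alpha_{\bar b}x)_i=\pm y_{i,1-\alpha_i}.
\]
The signs depend only on $a,b,\alpha_i$ and can be absorbed by reindexing within row $\alpha$ of $A$ and of $C$. After this,
\[
J_{ab}=\sum_{\alpha,\,y}A\bigl(\alpha;(y_{i,\alpha_i})_i\bigr)\,B(y)\,C\bigl(\alpha;(y_{i,1-\alpha_i})_i\bigr),
\]
which is the trilinear form of $S^{\otimes h}$.
\end{proof}

\subsection{Bilinear stability of the new algorithm}\label{sec:alg}

Fix $d\ge2$ and let $q$ be the least power of $3$ with $q\ge d^2$. Put
\[
M_d=2^{d(d+1)/2},\qquad N_d=2^dq^{d(d+1)/2}.
\]
Then $M_d\le N_d$ and $\log N_d=O(d^2\log d)$. For $n\ge N_d$, define
\[
\beta^{(0)}=\beta_{\lceil n/M_d\rceil,\lceil n/N_d\rceil,\lceil n/N_d\rceil},\qquad
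\beta^{(h)}=\beta_{2^h,2q^h,2q^h}\otimes\beta^{(h-1)},\quad h=1,\dots,d.
\]
Each $\beta^{(h)}$ is a matrix multiplication, and the three dimensions of $\beta^{(d)}$ lie between $n$ and $2n$. Algorithm $P_0$ is the conventional algorithm for $\beta^{(0)}$. Algorithm $P_h$ evaluates $\beta^{(h)}$ by applying \eqref{eq:identity} blockwise, in three steps:
\begin{enumerate}[\upshape (i)]
\item evaluate $H\otimes\beta^{(h-1)}$ by \eqref{eq:H}, using $P_{h-1}$ for the block products;
\item evaluate each $J_{ab}\otimes\beta^{(h-1)}$ by $h$ recursive levels of \eqref{eq:S}, using the conventional algorithm for the block products;
\item for each output, add its two contributions from (ii) and subtract the sum from that of (i).
\end{enumerate}
We multiply $n\times n$ matrices by padding them with zeros and running $P_d$.

\begin{proposition}\label{prop:growth}
For $n\ge N_d$, the resulting decomposition of $\beta_{n,n,n}$ satisfies
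\[
r\le8(3d+1)2^{-d}n^3,\qquad E_2\le2(3d+1)2^{d/2}n .
\]
\end{proposition}

\begin{proof}
Let $f_h$ be the number of terms of $P_h$, and $g_h$ its factor $E_2$, each divided by the corresponding quantity for the conventional algorithm. Then $f_0=g_0=1$. The conventional algorithm for $\beta_{2^h,2q^h,2q^h}$ has $2^{h+2}q^{2h}$ terms and $E_2=2q^h$. So Lemma~\ref{lem:identity} and \eqref{eq:S} give
\[
f_h\le\tfrac12f_{h-1}+2^{-h}(1+2/q)^h,\qquad
g_h\le\sqrt2\,g_{h-1}+\xi^h,\qquad\xi\coloneqq\sqrt2+q^{-1/2}.
\]
Since $h\le d$, $d\ge2$ and $q\ge d^2$, we have $(1+2/q)^h\le3$ and $\xi^h\le3\cdot2^{h/2}$. Hence $f_d\le(3d+1)2^{-d}$ and $g_d\le(3d+1)2^{d/2}$. Padding accounts for the factors $8$ and $2$.
\end{proof}

Up to a factor $O(d^{3/2})$, this matches the bound $E_2\ge n\sqrt{n^3/r}$ of Corollary~\ref{cor:growth}.

\subsection{Error analysis of the new algorithm}

It remains to account for every rounding error, including those in the additions. In the programs built here, each derivative $\partial\widehat C_z/\partial\delta_g$ at $\delta=0$ is a bilinear form in the inputs. Let $\norm{\,\cdot\,}_\nu$ denote the sum of the singular values of its coefficient matrix, and put
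\[
\Gamma(P)\coloneqq\max_z\sum_g\Bigl\lVert\frac{\partial\widehat C_z}{\partial\delta_g}\Big|_{\delta=0}\Bigr\rVert_\nu .
\]
Padding with zeros does not increase $\Gamma$. Random sign scaling, which has been used for fast matrix multiplication in \cite{MalikBecker}, turns $\Gamma$ into an error bound for every input.

\begin{lemma}\label{lem:signs}
Let $P$ be such a program for $\beta_{n,n,n}$, and let $D_1,D_2,D_3$ be independent, uniformly random diagonal sign matrices. The randomized program $D_1P(D_1AD_2,D_2BD_3)D_3$ satisfies
\[
\Ex\,e_{ij}(A,B)\le(\Gamma(P)+3n)\norm{A}_{\max}\norm{B}_{\max}.
\]
\end{lemma}

\begin{proof}
Distinct entries of $A'=D_1AD_2$ are uncorrelated, so $\Ex\,\varphi(A')^2\le\norm{\varphi}_2^2\norm{A}_{\max}^2$ for every linear functional $\varphi$. The same holds for $B'=D_2BD_3$. By the singular value decomposition and Cauchy--Schwarz, every bilinear form $F$ satisfies $\Ex|F(A',B')|\le\norm{F}_\nu\norm{A}_{\max}\norm{B}_{\max}$. This bounds the errors made in $P$. The three scalings, each performed with one operation per entry, contribute at most $n\norm{A}_{\max}\norm{B}_{\max}$ apiece.
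\end{proof}

Say that a bilinear operator has \emph{width} $\kappa$ if each of its outputs is a sum of $\kappa$ products of two input entries, with no entry occurring twice in that output. Then $\beta_{m,k,n}$ has width $k$, the operator $S$ has width $q$, and widths multiply under $\otimes$. With pairwise summation, the conventional algorithm for $\beta_{m,k,n}$ has $\Gamma\le k(1+\lceil\log_2k\rceil)$.

\begin{lemma}\label{lem:level}
Let $P$ be a program for an operator $\beta'$ of width $\kappa$. Let $\D$ be a decomposition of a bilinear operator $\beta$ with $r$ terms, whose functionals have at most $s$ nonzero coefficients each. Evaluate $\beta\otimes\beta'$ by computing the functionals of $\D$ blockwise, calling $P$ once for each term, and summing the results pairwise. The resulting program has
\[
\Gamma\le E_2(\D)\bigl(\Gamma(P)+(4s+\log_2r)\kappa\bigr).
\]
\end{lemma}

\begin{proof}
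Fix an output $(z,z')$ and let $\omega_t=\norm{\varphi_t}_2\norm{\psi_t}_2|w_{tz}|$, so that $\sum_t\omega_t\le E_2(\D)$. There are three kinds of operations.

For an operation inside the $t$th call of $P$, the coefficient matrix of the derivative is the Kronecker product of $w_{tz}\varphi_t\psi_t^\tp$ with the corresponding matrix for $P$. These operations contribute at most $\omega_t\Gamma(P)$.

Computing $\varphi_t$ takes at most $2s-1$ block operations, each producing a partial sum $\varphi'$ with $\norm{\varphi'}_2\le\norm{\varphi_t}_2$. To first order, an error in one entry of this block propagates through the exact operator $\beta'$. Only $\kappa$ entries affect the output $z'$, and each gives a derivative of the form $w_{tz}\varphi'(A)_e\psi_t(B)_{e'}$, of norm at most $\omega_t$. The same applies to $\psi_t$. These operations contribute at most $(4s-2)\kappa\omega_t$.

Finally, the $t$th summand of the output has norm $\kappa\omega_t$, and it takes part in at most $1+\lceil\log_2r\rceil$ operations. Adding the three contributions and summing over $t$ proves the claim.
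\end{proof}

\begin{proposition}\label{prop:error}
For $n\ge N_d$, the program of Section~\ref{sec:alg}, with pairwise summation, has
\[
\Gamma=O\bigl(2^{d/2}d\,n(\log n+d^3)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\kappa_h=2q^h\kappa_{h-1}$ be the width of $\beta^{(h)}$ and let $G_h=\Gamma(P_h)/\kappa_h$. Then $G_0=O(\log n)$. We bound the contributions of the three steps of $P_h$ to $G_h$.

The decomposition of $H$ has $s=4$ and at most $N_d^2\le n^2$ terms. By Lemma~\ref{lem:level}, step (i) contributes at most $\sqrt2(G_{h-1}+O(\log n))$.

The decomposition \eqref{eq:S} has $s\le q$, so each of its levels changes the ratio $G$ of $\Gamma$ to the width into at most $\xi(G+O(q))$. Starting from the conventional algorithm, $h$ levels give a ratio $\xi^h\,O(\log n+hq)$. Each output involves two of the operators $J_{ab}\otimes\beta^{(h-1)}$, and each of these has width $\kappa_h/2$. So step (ii) contributes $\xi^h\,O(\log n+hq)$.

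The two operations of step (iii) have results of norm at most $\kappa_h$, and together they contribute at most $2$.

Since $\xi^h\le3\cdot2^{h/2}$ and $q<3d^2$, we obtain
\[
2^{-h/2}G_h\le2^{-(h-1)/2}G_{h-1}+O(\log n+d^3).
\]
Sum over $h$ and use $\kappa_d\le2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
For (ii), take the least $d\ge2$ with $2^d\ge8(3d+1)\lambda$. Then $d=O(\log\lambda)$ and $2^d=O(\lambda d)$. Since $c<1/2$, we have $N_d\le n$ for large $n$, and $d=O(\sqrt{\log n})$. By Proposition~\ref{prop:growth}, the program uses at most $n^3/\lambda$ nonscalar multiplications. By Proposition~\ref{prop:error} and Lemma~\ref{lem:signs}, its randomized version has error constant
\[
O\bigl(n\sqrt\lambda\,d^{3/2}(\log n+d^3)\bigr)=O(n\sqrt\lambda\log^3n).
\]

For (iii), put $\lambda_0=2^d/(24d+8)$ and $g=2(3d+1)2^{d/2}$, and fix $d$ so large that $\lambda_0>1$ and $g\le\lambda_0^{1/2+\varepsilon}$. With $N=N_d$, Proposition~\ref{prop:growth} gives a fixed decomposition of $\beta_{N,N,N}$ with at most $N^3/\lambda_0$ terms and $E_2\le gN$. Let
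\[
\delta=\frac{\log\lambda_0}{2\log N},\qquad j=\Bigl\lceil\frac{\log(8\lambda)}{\log\lambda_0}\Bigr\rceil .
\]
If $\lambda\le n^\delta$ and $n$ is large, then $N^j\le n$. Pad $n$ to a multiple of $N^j$ that is at most $2n$. Apply $j$ levels of the fixed decomposition, followed by the conventional algorithm. This uses at most $8n^3\lambda_0^{-j}\le n^3/\lambda$ nonscalar multiplications. By Lemma~\ref{lem:level}, each level changes the ratio $G$ of $\Gamma$ to the width into at most $g(G+O(1))$. Hence
\[
\Gamma=O\bigl(ng^j(\log n+j)\bigr)=O(n\lambda^{1/2+\varepsilon}\log n),
\]
and Lemma~\ref{lem:signs} completes the proof.
\end{proof}

\section{Thin matrix multiplication}\label{sec:thin}

The proof of Theorem~\ref{thm:growth} gains from measuring $w_t$ in the $\ell_1$-norm, and it gives no trade-off for the Euclidean growth factor $\gamma$. When the number of terms is close to the number of outputs, a different argument does. Recall that $\norm{\beta_{m,k,n}}_\nu=mkn$, which is attained by the conventional algorithm \cite{Derksen}.

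\begin{theorem}[Growth factor near minimal rank]\label{thm:thin}
Every decomposition $\D$ of $\beta_{n,k,n}$ with $r$ terms satisfies
\[
\gamma(\D)\ge k^{3/2}\bigl(n^2-(k^2-1)(r-n^2)\bigr).
\]
\end{theorem}

\begin{proof}
Let $U_t\in\R^{n\times k}$ and $V_t\in\R^{k\times n}$ be the coefficient matrices of $\varphi_t$ and $\psi_t$, and let $W_t\in\R^{n\times n}$ be the output matrix of the $t$th term. For $Z\in\R^{n\times n}$ put $M_t(Z)=U_t^\tp ZV_t^\tp\in\R^{k\times k}$. Then
\begin{equation}\label{eq:thin}
\sum_{t=1}^rM_t(Z)_{ij}W_t=\begin{cases}Z&i=j,\\0&i\ne j.\end{cases}
\end{equation}
For $Z=xy^\tp$ this is the decomposition applied to $A=x\mathbf e_i^\tp$ and $B=\mathbf e_jy^\tp$, and the general case follows by linearity.

The $W_t$ span $\R^{n\times n}$, so the linear relations among them form a subspace of $\R^r$ of dimension $r-n^2$. By \eqref{eq:thin}, the $k^2-1$ linear maps
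\[
Z\mapsto\bigl(M_t(Z)_{ij}\bigr)_{t=1}^r\quad(i\ne j),\qquad Z\mapsto\bigl(M_t(Z)_{ii}-M_t(Z)_{11}\bigr)_{t=1}^r\quad(i>1)
\]
take values in this subspace. Their common kernel $\mathcal Z$ therefore has dimension at least $n^2-(k^2-1)(r-n^2)$.

For $Z\in\mathcal Z$ we have $M_t(Z)=f_t(Z)I_k$ with $f_t$ linear, and $Z=\sum_tf_t(Z)W_t$. The product of the $k$ largest singular values is submultiplicative \cite[Chapter~III]{Bhatia}. Together with the inequality of arithmetic and geometric means, this gives
\[
|f_t(Z)|^k=|\det M_t(Z)|\le\prod_{i=1}^k\sigma_i(U_t)\sigma_i(Z)\sigma_i(V_t)\le\bigl(k^{-3/2}\norm{U_t}_\F\norm{Z}_\F\norm{V_t}_\F\bigr)^k .
\]
Let $\Pi$ be the orthogonal projection onto $\mathcal Z$. The identity map of $\mathcal Z$ is $Z\mapsto\sum_tf_t(Z)\Pi W_t$. Taking its trace,
\[
\dim\mathcal Z=\sum_{t=1}^rf_t(\Pi W_t)\le k^{-3/2}\gamma(\D).\qedhere
\]
\end{proof}

The theorem applies to the fastest algorithms because of a result of Brockett and Dobkin \cite{BD}. We include a short proof over $\R$, which uses complementary sets of variables as in \cite{CKSU}.

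\begin{proposition}\label{prop:BD}
For fixed $k$ and $n\to\infty$, we have $\rank(\beta_{n,k,n})=n^2+o(n^2)$.
\end{proposition}

\begin{proof}
The lower bound $n^2$ is the number of outputs. For the upper bound, Kronecker powers and padding reduce the problem to $k=2$. Fix $h$, choose $l$ with $\binom{2l}{l}\ge h^2$, and choose distinct $l$-subsets $I_{ab}\subseteq\{1,\dots,2l\}$ for $1\le a,b\le h$. By padding we may assume $n=hm^l$ with $m\to\infty$. Split the two columns of $A$ and the two rows of $B$ into blocks $A_{a1},A_{a2},B_{1b},B_{2b}$ of length $m^l$.

For an $l$-set $I$, regard a block $v$ as the list of coefficients of a polynomial $v[I]$ in the variables $x_i$, $i\in I$, with all exponents in $\{1,\dots,m\}$. With $2h$ further variables $y_a,z_b$, put
\[
F=\sum_{a,b}\bigl(y_aA_{a1}[I_{ab}]+z_bA_{a2}[I_{ab}]\bigr),\qquad
G=\sum_{a,b}\bigl(z_bB_{1b}[I_{ab}^c]+y_aB_{2b}[I_{ab}^c]\bigr).
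\]
A product of summands with different $(a,b)$ misses some variable $x_i$. Such products involve only $O_h(m^{2l-1})$ monomials in all. A product of summands with the same $(a,b)$ involves only monomials $y_az_bx^\alpha$, $y_a^2x^\alpha$ and $z_b^2x^\alpha$ with $\alpha\in\{1,\dots,m\}^{2l}$. The coefficients of the monomials $y_az_bx^\alpha$ in $FG$ are thus the entries of $AB$.

So $FG$ is supported on a fixed set of at most $(1+2/h+o(1))n^2$ monomials. Its coefficients are linear combinations of its values at that many suitably chosen real points, and each value costs one multiplication. Since $h$ is arbitrary, the claim follows.
\end{proof}

\begin{corollary}[Tensor rank and nuclear norm]\label{cor:thin}
For fixed $k$ and $n\to\infty$, every decomposition $\D$ of $\beta_{n,k,n}$ with $(1+o(1))\rank(\beta_{n,k,n})$ terms satisfies
\[
\gamma(\D)\ge\bigl(\sqrt k-o(1)\bigr)\norm{\beta_{n,k,n}}_\nu .
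\]
\end{corollary}

The conventional algorithm uses $k+o(1)$ times as many multiplications as a fastest one. So here too a speedup costs at least its square root.

\section{Conclusion}

Miller's theorem says that no saving in multiplications is compatible with componentwise accuracy. Theorem~\ref{thm:main} describes what happens when we ask only for accuracy in the max norm: savings become possible, and their price is the square root of the speedup. Both halves of the proof pass through the single growth factor $E_2$, which supports the thesis of \cite{DaiLim} that growth factors are the right counterpart of the number of terms.

We have not determined the whole trade-off. The lower bound holds for every speedup, but we match it only for subpolynomial speedups and, to first order, for exponents near $3$. We do not know whether it is attained at exponents such as $\log_27$ or $9/4$. Our upper bounds use random signs, and a deterministic program may have to pay more than $\sqrt\lambda$ on its worst input. For the stability factor $E_1$ and for thin products we have proved lower bounds only.

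\end{document}
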